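\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\A}{{\mathbb{A}}}
\newcommand{\C}{{\mathbb{C}}}
\renewcommand{\H}{{\mathbb{H}}}
\newcommand{\N}{{\mathbb{N}}}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Gs}{{\mathsf{G}}}
\newcommand{\Fcal}{{\mathcal{F}}}
\newcommand{\Lcal}{{\mathcal{L}}}
\newcommand{\Mcal}{{\mathcal{M}}}
\newcommand{\Ncal}{{\mathcal{N}}}
\newcommand{\Ocal}{{\mathcal{O}}}
\newcommand{\Rcal}{{\mathcal{R}}}
\newcommand{\Sing}{{\mathfrak{S}}}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
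\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Surfaces, ribbon graphs, quaternions, and class numbers]{Surfaces, ribbon graphs, quaternions,\\ and class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nondegenerate integral $\SL_2$-local systems on a surface with given boundary traces form finitely many mapping class group orbits. We prove a mass formula for the average of this class number, for every surface with nonempty boundary and Euler characteristic at most $-2$. The average is a Weil--Petersson volume times a sum of two Euler products, the second of which comes from Hilbert reciprocity. We also count hyperbolic surfaces with integral traces, and braid group orbits of integral Stokes matrices of rank $4$.
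\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sect:1}
\subsection{\unskip}
Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $n\geq1$ labelled boundary curves, and let $\pi=\pi_1(\Sigma)$. Put $m=2g-2+n$, so that $\pi$ is free of rank $m+1$. For $k\in\Z^n$, let $X_k$ be the moduli space of $\SL_2(\C)$-local systems on $\Sigma$ with boundary traces $k$. A point of $X_k$ is \emph{integral} if its trace along every loop is an integer. It is \emph{degenerate} if some essential simple closed curve has trace $\pm2$, or if its restriction to some $\pi_1$-injective pair of pants is reducible. For $m\geq2$, the degenerate points are those lying on the image of a nonconstant morphism $\A^1\to X_k$ (see \cite{Whang3} and \cite[Section 6.1]{FW}). Whang \cite{Whang2} proved that the nondegenerate integral points of $X_k$ form finitely many orbits under the pure mapping class group $\Gamma(\Sigma)$. We write $h(k)$ for the number of these orbits, and call it the \emph{class number} of $X_k$.

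\begin{problem}\label{problem}
Determine the size of $h(k)$ in terms of local data.
\end{problem}

For the one-holed torus, $X_k$ is the Markoff surface $x^2+y^2+z^2-xyz-2=k$. Ghosh and Sarnak \cite{GS} found explicit fundamental sets in this case, and showed that their class numbers have average of order $(\log|k|)^2$. The study of class numbers for general $(g,n)$ is proposed in the introductions of \cite{GS} and \cite{Whang2}. For the two-holed torus, Fan and Whang \cite{FW} identified $X_k$ with a variety of Stokes matrices and refined the finiteness theorem. As far as we know, not even the average order of $h(k)$ has been determined for any surface with $m\geq2$.

We solve Problem \ref{problem} on average for all such surfaces. The local data are as follows. At the real place, let $\Vol_{g,n}(L_1,\dots,L_n)$ be the Weil--Petersson volume of the moduli space of hyperbolic structures on $\Sigma$ with geodesic boundary of lengths $L_i$. By Mirzakhani \cite{Mir}, it is a polynomial of degree $3m-n$ whose top degree part is
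\begin{equation}\label{W}
W(L)=\sum_{d_1+\dots+d_n=3g-3+n}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle\prod_{i=1}^n\frac{L_i^{2d_i}}{2^{d_i}d_i!}.
\end{equation}
Here the brackets are the intersection numbers of $\psi$-classes on $\overline{\Mcal}_{g,n}$.

At a prime $p$, let $H_p$ be the norm one group of the quaternion division algebra over $\Q_p$. For $\rho\in\Hom(\pi,\SL_2(\Z_p))$, let $M_p(\rho)\leq\infty$ be the number of maximal orders of $\Mat_2(\Q_p)$ containing $\rho(\pi)$. Fix $q\geq1$ and $a\in\Z^n$, and let $\mathbf 1_p(\rho)$ be the indicator of the condition that the boundary traces of $\rho$ are congruent to $a$ modulo $q\Z_p$. Using Haar probability measures, put
\begin{align*}
\alpha_p&=\Big(1-\frac1{p^2}\Big)^m\int_{\Hom(\pi,\SL_2(\Z_p))}\frac{\mathbf 1_p(\rho)}{M_p(\rho)}\,d\rho,\\
\beta_p&=\frac12\Big(\frac{p+1}{p^2}\Big)^m\int_{\Hom(\pi,H_p)}\mathbf 1_p(\rho)\,d\rho,
\end{align*}
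and define
$$\Sing(a,q)=\prod_p(\alpha_p+\beta_p)+\prod_p(\alpha_p-\beta_p).$$
For $p\nmid q$, Lemma \ref{weights} below gives
\begin{equation}\label{alphabeta}
\alpha_p=\Big(1-\frac1{p^2}\Big)^m-\frac{(p-1)^m}{2p^{2m}},\qquad\beta_p=\frac{(p+1)^m}{2p^{2m}},
\end{equation}
so the products converge absolutely for $m\geq2$. We write $\Sing_m$ for the value at $q=1$.

\begin{theorem}\label{mainthm}
Suppose that $m\geq2$. Fix $q$ and $a$ as above, signs $\varepsilon_1,\dots,\varepsilon_n$, and $c>0$. As $K=\max K_i\to\infty$ subject to $\min K_i\geq K^c$, we have
$$\sum_{\substack{3\leq\varepsilon_ik_i\leq K_i\\ k\equiv a\bmod q}}h(k)=\big(2^{m-1}\Sing(a,q)+o(1)\big)K_1\cdots K_n\Vol_{g,n}(2\log K_1,\dots,2\log K_n).$$
\end{theorem}

The constant $\Sing(a,q)$ is positive whenever $\alpha_p+\beta_p>0$ for all $p\mid q$. For a surface of genus $g\geq2$ with one boundary curve, the theorem gives
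$$\sum_{3\leq|k|\leq K}h(k)\sim\frac{2^{2g-3}\,\Sing_{2g-1}}{3^g\,g!\,(3g-2)!}\,K(\log K)^{6g-4}.$$

\begin{remark}
The numbers $\alpha_p$ and $\beta_p$ are the volumes of the $p$-adic integral characters whose quaternion algebra is split and nonsplit respectively, for the quotient of the Haar measures on $\SL_2^{m+1}$ and $\PGL_2$ and their twisted forms. The first product in $\Sing(a,q)$ is therefore the usual singular series. The second is a correction of Brauer--Manin type. It is invisible for Markoff surfaces, since for $m=1$ the formulas \eqref{alphabeta} give $\alpha_p+\beta_p=1$ and $\prod_p(\alpha_p-\beta_p)=0$. For every $m\geq2$ and $q=1$ it is positive, so there are more integral points than the singular series predicts. For example,
\begin{equation}\label{S2}
\Sing_2=\prod_p\Big(1-\frac2{p^2}+\frac2{p^3}+\frac1{p^4}\Big)+\prod_p\Big(1-\frac3{p^2}\Big).
\end{equation}
\end{remark}

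The proof also describes a typical integral local system. Call a representation $\pi\to\SL_2(\R)$ \emph{Schottky} if it is faithful, discrete and convex cocompact.

\begin{theorem}\label{mainthm2}
Take $q=1$ and pass to the limit in Theorem \ref{mainthm}.
\begin{enumerate}
\item The proportion of orbits that are Schottky tends to $1$.
\item Let $D$ be a product of an even number of distinct primes. The proportion of orbits whose monodromy spans the quaternion algebra of discriminant $D$ tends to $2\Sing_m^{-1}\prod_{p\mid D}\beta_p\prod_{p\nmid D}\alpha_p$.
\item Consider oriented hyperbolic surfaces of type $(g,n)$, with labelled geodesic boundary, on which $2\cosh(\ell/2)$ is an integer for the length $\ell$ of every closed geodesic. Up to isomorphism, the number of those whose boundary lengths satisfy $2\cosh(L_i/2)\leq K_i$ is asymptotic to
$$2^{3-4g-n}\,\Sing_m\,K_1\cdots K_n\Vol_{g,n}(2\log K_1,\dots,2\log K_n).$$
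\end{enumerate}
\end{theorem}

Next, let $V_f(4)$ be the variety of $4\times4$ unipotent upper triangular matrices $s$ with $\det(\lambda+s^{-1}s^T)=f(\lambda)$. By \cite[Theorem 1.3]{FW}, its integral points form finitely many orbits under the braid group $B_4$ if $f$ has no repeated root. Call a point nondegenerate if it is not on the image of a nonconstant morphism $\A^1\to V_f(4)$. For $k\in\Z^2$, let $b(k)$ be the number of nondegenerate integral $B_4$-orbits for
$$f=f_k=\lambda^4-k_1k_2\lambda^3+(k_1^2+k_2^2-2)\lambda^2-k_1k_2\lambda+1.$$

\begin{corollary}\label{maincor}
We have $\sum_{3\leq k_2<k_1\leq K}b(k)\sim\frac23\,\Sing_2\,K^2(\log K)^4$.
\end{corollary}

Our main term is computed by an idea of Erlandsson and Souto \cite{ES}. They counted the geodesics of given commutator length on one fixed closed hyperbolic surface, by counting maps from trivalent graphs with long edges. Related counts are due to Park \cite{Park} for commutators in free groups and to Wright \cite{Wright} for subgroups of surface groups. The integral points of $X_k$, however, do not belong to one Fuchsian group. They are spread over the unit groups of all indefinite quaternion algebras over $\Q$, including $\SL_2(\Z)$, and every algebra contributes a positive proportion. The main new ingredient is an upper bound which is summable over these algebras and loses no logarithm (Proposition \ref{tail}). We also need a reduction theory valid for all nondegenerate points (Proposition \ref{reduction}), and a sieve which removes the choice of a maximal order (Lemma \ref{sieve}).

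Our results concern averages only. We do not estimate $h(k)$ for an individual $k$, and we do not extend the Hasse principle for almost all Markoff surfaces \cite{GS,Mishra} to other $(g,n)$.

\subsection*{Organization of the paper}
Section \ref{sect:2} collects facts about quaternion orders and their lattice points. Section \ref{sect:3} develops the reduction theory, and Section \ref{sect:4} proves the upper bounds. Theorems \ref{mainthm} and \ref{mainthm2} are proved in Section \ref{sect:5}, and Corollary \ref{maincor} in Section \ref{sect:6}.

From now on $m\geq2$. We write $\Gs=\SL_2(\R)$, acting on the upper half plane $\H$ with base point $o=i$, and $\N=\{1,2,\dots\}$. Implied constants may depend on $g,n,c,q$, and on an arbitrary $\epsilon>0$ where it appears.

\section{Quaternion orders}\label{sect:2}
In this section, we pass from integral characters to representations in arithmetic Fuchsian groups. The multiplicity involved is studied in Section \ref{sect:2.1}, and the lattice point estimates are in Section \ref{sect:2.2}.

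\subsection{Integral characters}\label{sect:2.1}
Let $\rho$ be an irreducible $\SL_2(\C)$-representation of a finitely generated free group, with integral traces. Its image spans a quaternion algebra over $\Q$ and an order in that algebra \cite[Section 3.2]{MR}. Let $D(\rho)$ be the discriminant of the algebra. If some trace exceeds $2$ in absolute value, then the algebra is indefinite, so $D(\rho)$ is squarefree with an even number of prime factors. The letter $D$ will always denote such an integer, and $\omega(D)$ its number of prime factors.

Fix a maximal order $\Ocal_D$ in an algebra $B_D\subset\Mat_2(\R)$ of discriminant $D$, with $\Ocal_1=\Mat_2(\Z)$. Let $\Lambda_D\subset\Gs$ be its norm one group. Give $\Gs$ the Haar measure obtained by dividing Lebesgue measure on $\Mat_2(\R)$ by $d(\det)$. We use the following classical facts, due largely to Eichler \cite[Chapters 28, 30, 38, 39]{Voight}.
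\begin{enumerate}
\item[(E1)] All maximal orders of $B_D$ are conjugate. The normalizer of $\Ocal_D$ in $B_D^\times$ contains $\Q^\times\Lambda_D$ with index $2^{\omega(D)+1}$.
\item[(E2)] The group $\Lambda_D$ is dense in $\prod_{p\mid D}H_p\times\prod_{p\nmid D}\SL_2(\Z_p)$. Its covolume in $\Gs$ is $\zeta(2)\phi(D)$. If $D>1$, it is cocompact and has no parabolic element.
\item[(E3)] A quadratic order of class number $h$ has at most $2^{\omega(D)+1}h$ optimal embeddings in $\Ocal_D$ up to conjugation by $\Lambda_D$.
\end{enumerate}
The class number of discriminant $d$ is $O(|d|^{1/2+\epsilon})$. Hence (E3) shows that the elements of $\Lambda_D$ of trace $x\neq\pm2$ fall into $O(2^{\omega(D)}(1+|x|)^{1+\epsilon})$ conjugacy classes.

For an irreducible representation $\rho$ into $\Lambda_D$, the number of maximal orders containing its image is $M(\rho)=\prod_{p\nmid D}M_p(\rho)$. By (E1) and the Skolem--Noether theorem, the representations into $\Lambda_D$ with the same character as $\rho$ form exactly
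\begin{equation}\label{mult}
2^{\omega(D)+1}M(\rho)
\end{equation}
conjugacy classes under $\Lambda_D$.

For $A,B\in\SL_2$, put $\Delta(A,B)=\tr(ABA^{-1}B^{-1})-2$. It vanishes exactly when the pair is reducible. If $A,B\in\Lambda_D$ and $\Delta\neq0$, then $|\Delta|$ is the reduced discriminant of the order $\Z[A,B]$, so $D\mid\Delta$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item The function $1/M_p$ on $\Hom(\pi,\SL_2(\Z_p))$ is continuous. It equals $1$ unless there is an invariant line modulo $p$, and its mean is $1-\frac12(p+1)^{-m}$.
\item Let $A,B\in\Lambda_D$ have traces $x,y\neq\pm2$ and $\Delta\neq0$. Let $s$ be the largest integer whose square divides both $x^2-4$ and $y^2-4$. Then $M(A,B)\ll|\Delta|^\epsilon s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximal orders containing the image of $\rho$ form the subtree $T$ fixed by $\rho$ in the Bruhat--Tits tree. Let $v_0$ be the vertex $\Mat_2(\Z_p)$. Its neighbours in $T$ correspond to the invariant lines modulo $p$.

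(1) Intersecting $T$ with the ball of radius $r$ about $v_0$ changes $1/|T|$ by at most $1/r$, and gives a locally constant function. This proves continuity. The tree $T$ is finite unless $\rho$ is reducible, hence almost everywhere. With $\kappa(v)=1-\frac12\deg_T(v)$, we then have $\sum_{v\in T}\kappa(v)=1$. Haar measure on $\Hom(\pi,\SL_2(\Q_p))$ is invariant under $\PGL_2(\Q_p)$, and this group can interchange any two vertices. Therefore
$$\int_{v_0\in T}\frac1{|T|}=\sum_v\int_{v_0,v\in T}\frac{\kappa(v)}{|T|}=\sum_v\int_{v_0,v\in T}\frac{\kappa(v_0)}{|T|}=\int_{v_0\in T}\kappa(v_0).$$
Each of the $p+1$ lines is invariant with probability $(p+1)^{-m-1}$, which gives the mean.

(2) The shape of $T$ is known (see \cite{AC}), and we include the argument. If $T$ contains a path of length $j$, then $A$ and $B$ are simultaneously triangular modulo $p^j$, so $p^j\mid\Delta$. Choose a longest path in $T$, and let $v\in T$ be at distance $j\geq1$ from it. By maximality, the projection of $v$ to the path is the centre of a tripod in $T$ with legs of length $j$. So $A$ and $B$ preserve three lines modulo $p^j$ which are distinct modulo $p$. They are thus scalar modulo $p^j$, whence $p^j\mid s$. It follows that $|T|=1$ for $p\nmid\Delta$, and $|T|\leq3(v_p(\Delta)+1)p^{v_p(s)}$ in general. Now multiply over $p$.
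\end{proof}

\subsection{Lattice points}\label{sect:2.2}
Let $\Fcal_D\subset\H$ be a fundamental domain for $\Lambda_D$, the standard one if $D=1$. For $\Lambda\subset\Gs$, write $N_\Lambda(x,y;\ell)=\#\{\gamma\in\Lambda:d(x,\gamma y)\leq\ell\}$.

\begin{lemma}\label{spectral}
Let $\Lambda$ be a congruence subgroup of $\Lambda_D$ containing $-1$. For $\ell\geq1$,
$$N_\Lambda(x,y;\ell)\ll\frac{e^\ell}{\vol(\Lambda\backslash\Gs)}+e^{3\ell/4}.$$
If $D>1$, the implied constant is absolute. If $D=1$ and $x,y\in\Lambda_1\Omega$ with $\Omega$ compact, it depends only on $\Omega$.
\end{lemma}

\begin{proof}
Let $\chi_x$ be the function on $\Lambda\backslash\H$ obtained by summing the indicator of the unit ball about $x$ over $\Lambda$. Let $T_\ell$ be the operator of integration over balls of radius $\ell$. Then $N_\Lambda(x,y;\ell)\ll\langle T_{\ell+2}\chi_x,\chi_y\rangle$, and the constant functions contribute the first term. On their orthogonal complement the Laplacian is at least $3/16$, by Selberg \cite{Sel} and Jacquet--Langlands \cite{JL}. So $T_{\ell+2}$ has norm $O(e^{3\ell/4})$ there.

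It remains to bound $\|\chi_x\|_2^2\ll N_{\Lambda_D}(x,x;2)$. This is clear for $D=1$. For $D>1$, every conjugate of $\Lambda_D$ meets the open set $\{|\tr-2|<1\}$ only in the identity. Hence it has $O(1)$ elements in any fixed compact subset of $\Gs$.
\end{proof}

\begin{lemma}\label{exit}
For $x,y\in\Fcal_1$ and $\ell\geq1$, there are $O(e^\ell)$ matrices $\gamma\in\SL_2(\Z)$ which are not upper triangular and satisfy $d(x,\gamma y)\leq\ell$.
\end{lemma}

\begin{proof}
Changing $\ell$ by $O(1)$, assume $x=iT$ and $y=iT'$ with $T,T'\geq1$. Put $R=e^{\ell/2}$. The columns $v,w$ of $\diag(T^{-1/2},T^{1/2})\gamma$ satisfy $|v|\ll R/\sqrt{T'}$ and $|w|\ll R\sqrt{T'}$. Since the lower left entry of $\gamma$ is nonzero, the number of possible $v$ with $|v|\leq X$ is zero for $X<\sqrt T$, and otherwise is $O((X\sqrt T+1)X/\sqrt T)=O(X^2)$. Given $v$, the vector $w$ is determined modulo $\Z v$, so there are $O(R\sqrt{T'}/|v|)$ choices for it. A dyadic sum over $|v|$ gives $O(R^2)$.
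\end{proof}

By the Cartan decomposition, every $\gamma\in\Gs\setminus\SO(2)$ acts on $\R^2$ as
\begin{equation}\label{cartan}
\gamma(\cdot)=t\det(\cdot,u')\,u+O(1/t),\qquad t=e^{d(o,\gamma o)/2}.
\end{equation}
Here $u$ and $u'$ are the unit vectors, determined up to a common sign, along the major axes of the images of the unit circle under $\gamma$ and $\gamma^{-1}$. The lines $\R u,\R u'\in\P^1(\R)=\partial\H$ are the endpoints of the rays from $o$ through $\gamma o$ and $\gamma^{-1}o$. Haar measure is
\begin{equation}\label{haar}
d\gamma=\tfrac12(t-t^{-3})\,dt\,du\,du',
\end{equation}
where $u$ and $u'$ each run over the whole unit circle with its arc length.

We use the following form of the lattice point theorem in sectors; see \cite[Sections 1.2 and 7]{GN}.

\begin{theorem}\label{sector}
Let $\Lambda\subset\Gs$ be a lattice, let $b,b'\in\Gs$, let $I,I'$ be arcs of the unit circle, and let $\theta>1$. As $T\to\infty$, the number of points of $b\Lambda b'$ in the set $\{T\leq t<\theta T,\ u\in I,\ u'\in I'\}$ is asymptotic to the volume of this set divided by $\vol(\Lambda\backslash\Gs)$.
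\end{theorem}

\section{Ribbon graphs}\label{sect:3}
In this section, we attach a metric ribbon graph to each nondegenerate integral point. After fixing terminology in Section \ref{sect:3.1}, we construct the graph in Section \ref{sect:3.2}, and show that it is unique when its edges are long. Section \ref{sect:3.3} shows that short edges are rare.

\subsection{Spines}\label{sect:3.1}
A \emph{spine} is a trivalent graph $G\subset\Sigma$ onto which $\Sigma$ deformation retracts, taken up to isotopy. Its vertex set $V$ and edge set $E$ have $2m$ and $3m$ elements. It is a ribbon graph with $n$ labelled faces. Two spines are in the same $\Gamma(\Sigma)$-orbit if and only if they are isomorphic as such, and the stabilizer of $G$ modulo boundary twists is $\Aut(G)$ (see \cite{Penner}). Fix a set $\Rcal$ of representatives for these finitely many orbits.

For $\ell\in\R^E$, put $|\ell|=\sum_e\ell_e$. Let $P_i(\ell)$ be the sum of the $\ell_e$ around the $i$th face, with multiplicity, so that $\sum_iP_i(\ell)=2|\ell|$.

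\begin{definition}
A \emph{realization} on $G$ of $\rho\colon\pi\to\Gs$ is a $\rho$-equivariant map $f\colon\tilde G\to\H$ from the universal cover which is geodesic on edges. Its vector of edge lengths is $\ell(f)\in\R^E$. It is \emph{$\vartheta$-spread} if the three edges at each vertex make angles at least $\vartheta$ with each other.
\end{definition}

\begin{definition}
A local system on a graph is \emph{admissible} if every embedded cycle has trace different from $\pm2$, and its restriction to every connected subgraph of first Betti number $2$ is irreducible.
\end{definition}

Let $\Ncal$ be the set of nondegenerate integral points of all the $X_k$ with $\min|k_i|\geq3$. For $\rho\in\Ncal$, no noncontractible simple closed curve has trace $\pm2$. It follows that $\rho$ is admissible on every spine. Indeed, a connected subgraph of first Betti number $2$ thickens to a pair of pants or to a one-holed torus. In the latter case, reducibility would force its boundary to have trace $2$. By Section \ref{sect:2.1}, we may regard $\rho$ as a representation into $\Gs$, unique up to conjugation by $\GL_2(\R)$.

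\subsection{Reduction}\label{sect:3.2}
Write $(x|y)_z$ for the Gromov product in $\H$. We need the standard \emph{chain lemma}, which follows by induction from hyperbolicity. There is an absolute constant $c_0$ such that, if a sequence of points satisfies $(z_{j-1}|z_{j+1})_{z_j}\leq C$ and $d(z_j,z_{j+1})\geq3C+c_0$ for all $j$, then $(z_i|z_l)_{z_j}\leq C+c_0$ for all $i<j<l$. In particular, $d(z_0,z_N)\geq\sum_{j<N}d(z_j,z_{j+1})-2N(C+c_0)$.

\begin{proposition}\label{reduction}
Every $\rho\in\Ncal$ has a realization $f$ on some spine such that
$$P_i(\ell(f))\leq2\log|k_i|+O(1)\qquad(1\leq i\leq n).$$
If all its edges are longer than $R_0$, then $f$ is $\vartheta_0$-spread. Here $R_0,\vartheta_0>0$ depend only on $(g,n)$.
\end{proposition}

\begin{proof}
Choose a spine $G$ and a realization $f$ whose total length is within $1$ of the infimum over all such pairs. Let $A$ be a large absolute constant. By the pigeonhole principle, there is an $R=(60mA)^j$ with $0\leq j\leq3m$ such that no edge has length in $(R,60mAR]$. Put $r=6mR$ and $L=Ar$. Each edge is then \emph{short}, of length at most $R$, or \emph{long}, of length more than $10L$. A run of short edges around a face has length at most $r$, so we need only consider faces with a long edge.

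Lift such a face to a path in $\H$, and let $z_j$ be the initial points of its successive long edges. We claim that $(z_{j-1}|z_{j+1})_{z_j}\leq2L$ for all $j$. Given this, the chain lemma shows that the translation length of the boundary monodromy is at least $P_i(\ell(f))-O(L)$. This translation length is at most $2\log|k_i|$, so the first assertion follows.

Suppose that the claim fails at some $z_j$. The path arrives at a point $x$ along a long half-edge $\eta$, follows a run $\sigma$ of short edges to $x'=z_j$, and leaves along a long half-edge $\eta'$. Let $y$ and $y'$ be the points at distance $L$ from $x$ and $x'$ along these half-edges. By hyperbolicity, $d(y,y')=O(r)$. Here and in the next two paragraphs, implied constants are absolute.

If $\eta\neq\eta'$ in $G$, detach $\eta$ and slide it along $\sigma$ and then along $\eta'$ as far as $y'$. Erasing the bivalent vertex left behind, we obtain a new spine. After straightening its edges, the total length has dropped by at least $L-O(r)$. For large $A$ this is a contradiction.

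If $\eta=\eta'$ in $G$, then $\sigma$ is a cyclically reduced loop, parallel to a boundary curve of the thickening of the short edges. This is a noncontractible simple closed curve which meets $G$ once, on $\eta$. Its monodromy $C$ has integral trace different from $\pm2$, and satisfies $Cx=x'$ and $Cy=y'$. Thus $C$ moves both $x$ and $y$ by $O(r)$. If $C$ is elliptic, it rotates by $\pi$ or $\pm2\pi/3$. Then $x$ and $y$ are within $O(r)$ of its fixed point, which contradicts $d(x,y)=L$. If $C$ is hyperbolic, its translation length lies between $1$ and $r$. Then $x$ and $y$ are within $O(r)$ of its axis, so $d(C^lx,y)=O(r)$ for some $l\in\Z$. A power of the Dehn twist about the curve moves the end of $\eta$ from $x$ to $C^lx$ and changes nothing else. Again the length drops by $L-O(r)$, a contradiction. This proves the claim.

Finally, any two half-edges at a vertex form a corner of some face. Cutting this corner between the midpoints of the two edges can shorten the face only by $O(1)$, by what we have proved. When both edges are long enough, this bounds their angle from below.
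\end{proof}

We call a realization as in Proposition \ref{reduction} \emph{reduced}.

\begin{lemma}\label{unique}
Let $\vartheta>0$, and let $f$ be a $\vartheta$-spread realization of $\rho\colon\pi\to\Gs$ on $G$ whose edges are sufficiently long in terms of $\vartheta$.
\begin{enumerate}
\item The representation $\rho$ is Schottky, and in particular nondegenerate.
\item We have $P_i(\ell(f))=2\log|k_i|+O_\vartheta(1)$.
\item If $f'$ is another such realization of $\rho$, on a spine $G'$, then $G'=G$ and $d(f(v),f'(v))=O_\vartheta(1)$ for every vertex $v$ of $\tilde G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain lemma applies to the image of every geodesic of $\tilde G$, with $C=O_\vartheta(1)$. This gives (2), and shows that $f$ is a quasi-isometric embedding, which gives (1).

The induced embedding $\partial\pi\to\partial\H$ depends only on $\rho$. If $v$ is the median of three ends of $\tilde G$, then $f(v)$ is within $O_\vartheta(1)$ of the centre of the corresponding ideal triangle. On the other hand, distinct vertices have images which are far apart. So $\rho$ determines which triples of ends have the same median. This relation determines the tree $\tilde G$ with its $\pi$-action. The ribbon structure is read off from the cyclic order on $\partial\pi$ given by $\Sigma$. Hence $G'=G$, and comparison with the centres gives the distance bound.
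\end{proof}

\subsection{Perimeters}\label{sect:3.3}

\begin{lemma}\label{linear}
The linear forms $P_1,\dots,P_n$ are independent.
\begin{enumerate}
\item If $e$ is a loop, then $\ell_e$ is one of the $P_i$. Otherwise $\ell_e$ is not in their span.
\item A nontrivial $\sigma\in\Aut(G)$ moves some edge $e$, and then $\ell_e-\ell_{\sigma e}$ is not in the span of the $P_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of an edge in $\sum a_iP_i$ is the sum of the $a_i$ on its two sides. If this vanishes for all three half-edges at a vertex, then the $a_i$ at the three corners vanish. This proves independence.

A loop in a trivalent ribbon graph bounds a face. Suppose that $e$ is not a loop and $\ell_e=\sum a_iP_i$. The corner values are $\frac12,\frac12,-\frac12$ at the endpoints of $e$, and zero at all other vertices. So no endpoint of $e$ is adjacent to a third vertex, contrary to $|V|\geq4$.

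A nontrivial automorphism fixes no half-edge. If it preserved every edge it would reverse them all, forcing $|V|\leq2$. Finally, the span of the $P_i$ consists of $\sigma$-invariant forms, while $\ell_e-\ell_{\sigma e}$ is nonzero and has average zero over $\langle\sigma\rangle$.
\end{proof}

Let $K_i$ be as in Theorem \ref{mainthm}, and let $C$ be a sufficiently large constant. Put
$$\Mcal=K_1\cdots K_n(\log K)^{3m-n},\qquad\Lcal=\{\ell\in\N^E:P_i(\ell)\leq2\log K_i+C\text{ for all }i\}.$$
The main term in Theorem \ref{mainthm} has order $\Mcal$ when it is nonzero.

\begin{corollary}\label{sums}
We have $\sum_{\ell\in\Lcal}e^{|\ell|}\ll\Mcal$. For fixed $0<\delta<c/4$, the terms with $\min\ell_e\leq3\delta\log K$ contribute $O(\delta\Mcal)+o(\Mcal)$. The terms with $\ell_e=\delta\log K+O(1)$ for some $e$, or with $\ell_e=\ell_{\sigma e}+O(1)$ for some $\sigma e\neq e$, contribute $o(\Mcal)$. The same holds for the corresponding integrals.
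\end{corollary}

\begin{proof}
Fix the values $P_i(\ell)$, which determine $e^{|\ell|}$. There remain $3m-n$ coordinates, each of size $O(\log K)$. By Lemma \ref{linear}, we may take $\ell_e$ or $\ell_e-\ell_{\sigma e}$ as one of these, except for $\ell_e$ when $e$ is a loop. In that case the condition gives $P_i(\ell)\leq\log K_i$ for some $i$, which saves a power of $K$. Now sum the geometric series in the $P_i$.
\end{proof}

\section{Upper bounds}\label{sect:4}
The goal of this section is Proposition \ref{tail} below. We treat the split algebra in Section \ref{sect:4.1} and the division algebras in Section \ref{sect:4.2}. The sieve is in Section \ref{sect:4.3}. Fix a spine $G$, and orient each edge $e$ from $e^-$ to $e^+$.

\begin{proposition}\label{tail}
There is an $\eta>0$ with the following property. For all $\ell\in\N^E$ and $Q\geq1$, the number of $\rho\in\Ncal$ with $D(\rho)\geq Q$ which have a realization $f$ on $G$ with $\ell_e(f)\leq\ell_e$ for all $e$ is $O(Q^{-\eta}e^{|\ell|})$.
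\end{proposition}

For a graph $F$, an element $\gamma\in\Gs^{E(F)}$ defines a local system on $F$. For $\ell\in\N^{E(F)}$, put
$$w_F^D(\ell)=e^{-|\ell|}\int_{\Fcal_D^{V(F)}}\#\big\{\text{admissible }\gamma\in\Lambda_D^{E(F)}:d(x_{e^-},\gamma_ex_{e^+})\leq\ell_e\text{ for all }e\big\}\,dx.$$
Suppose that $F$ is connected with first Betti number at least $2$. By unfolding, the integral is a constant multiple of a sum over the conjugacy classes of admissible representations $\pi_1(F)\to\Lambda_D$. The summand is the measure of the set of realizations with edge lengths at most $\ell$, viewed as a subset of $\H^{V(F)}$. Moving each vertex within a unit ball changes edge lengths by at most $2$. So, after replacing $\ell_e$ by $\ell_e+2$, Proposition \ref{tail} follows from
\begin{equation}\label{tailw}
\sum_{D\geq Q}w_G^D(\ell)\ll Q^{-\eta}.
\end{equation}

\subsection{The split algebra}\label{sect:4.1}

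\begin{lemma}\label{cusp}
Let $v\in V$ and $\Omega\subset\Fcal_1$. The part of $w_G^1(\ell)$ with $x_v\in\Omega$ is $O(\area(\Omega))$. In particular, $w_G^1(\ell)\ll1$.
\end{lemma}

\begin{proof}
Sort the $\gamma$ by the set $S$ of edges for which $\gamma_e$ is upper triangular. A cycle in $S$ would have trace $\pm2$, so $S$ is a forest. By Lemma \ref{exit}, each edge outside $S$ contributes a factor $O(e^{\ell_e})$, uniformly in $x$. Choose a root in each component of $(V,S)$, one of them being $v$. Now integrate out the other vertices, starting from the leaves, by means of
\begin{equation}\label{leaf}
\int_{\Fcal_D}N_{\Lambda_D}(x,y;\ell_e)\,dy\ll e^{\ell_e}.
\end{equation}
The roots range over sets of bounded area, and $x_v$ ranges over $\Omega$.
\end{proof}

\subsection{Division algebras}\label{sect:4.2}
Let $D>1$. We omit $\ell$ from the notation when we only restrict it to a subgraph. The quantity $w^D_F$ is multiplicative over components, and it obeys three rules.
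\begin{enumerate}
\item[(a)] If $F-e$ is obtained by deleting the interior of an edge, then Lemma \ref{spectral} gives
$$w_F^D\ll\big(\phi(D)^{-1}+e^{-\ell_e/4}\big)\,w^D_{F-e}.$$
\item[(b)] If a subgraph $F'$ meets every component of $F$, then $w_F^D\ll w_{F'}^D$. Indeed, we may delete edges by (a) until only $F'$ and trees attached to it remain, and then use \eqref{leaf}.
\item[(c)] Let $F'$ be obtained by merging two distinct edges $e,e'$ at a bivalent vertex. With $l=\ell_e+\ell_{e'}$, we have
$$w_F^D(\dots,\ell_e,\ell_{e'},\dots)\ll\sum_{1\leq j\leq l}e^{-(l-j)/2}\,w^D_{F'}(\dots,j,\dots).$$
\end{enumerate}
Rule (c) follows by unfolding the integral over the bivalent vertex. Indeed, two balls of radii $r,r'$ whose centres are at distance $d$ meet in a set of area
\begin{equation}\label{lens}
O(e^{(r+r'-d)/2}).
\end{equation}

Suppose that $A\in\Lambda_D$ has trace $x\neq\pm2$, and let $r$ be the distance from $u\in\H$ to the axis or fixed point of $A$. Then $2\sinh(d(u,Au)/2)$ equals $|x^2-4|^{1/2}\cosh r$ or $|x^2-4|^{1/2}\sinh r$ respectively. It follows that
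\begin{equation}\label{tube}
\area\{u\in U:d(u,Au)\leq j\}\ll\frac{R\,e^{j/2}}{1+|x|}
\end{equation}
for $R\geq1$, provided that $U$ projects into a segment of length $R$ of the axis. For elliptic $A$, the set $U$ is arbitrary.

\begin{lemma}\label{cycle}
If $F$ is a cycle, then $w_F^D\ll D^\epsilon$.
\end{lemma}

\begin{proof}
By (c), we may assume that $F$ has one edge, with length bound $\ell$. If $\ell\geq4\log D$, then Lemma \ref{spectral} gives $w_F^D\ll1$, since $\area(\Fcal_D)\asymp\phi(D)$. In general, the integral unfolds to a sum over conjugacy classes of elements $A$ of trace $x\neq\pm2$, with $|x|\ll e^{\ell/2}$. The summand is the area of $\{u:d(u,Au)\leq\ell\}$ modulo the centralizer of $A$, which is bounded by \eqref{tube} with $R=\ell$. The bound on conjugacy classes from (E3) now gives $w_F^D\ll2^{\omega(D)}e^{\epsilon\ell}$. This suffices for $\ell\leq4\log D$.
\end{proof}

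The next lemma treats all the algebras at once. It uses the fact that a character of a free group of rank $2$ is a triple of traces.

\begin{lemma}\label{ranktwo}
Let $H\subset G$ be a connected subgraph of first Betti number $2$ without leaves, and let $\ell\in\N^{E(H)}$. Then $\sum_{D>1}w_H^D(\ell)\ll e^{\epsilon|\ell|}$.
\end{lemma}

\begin{proof}
By (c), we may assume that $H$ is a theta graph or a dumbbell. For suitable generators with images $A,B$, a realization is a pair $(u,v)\in\H^2$ satisfying
\begin{align*}
&d(v,u)\leq\ell_1,\quad d(v,Au)\leq\ell_2,\quad d(v,Bu)\leq\ell_3&&\text{(theta graph),}\\
&d(u,Au)\leq\ell_1,\quad d(v,Bv)\leq\ell_2,\quad d(u,v)\leq\ell_3&&\text{(dumbbell).}
\end{align*}
The traces $x,y,z$ of $A,B,A^{-1}B$ are then $O(X),O(Y),O(Z)$, where $(X,Y,Z)$ is
$$\big(e^{(\ell_1+\ell_2)/2},e^{(\ell_1+\ell_3)/2},e^{(\ell_2+\ell_3)/2}\big)\quad\text{or}\quad\big(e^{\ell_1/2},e^{\ell_2/2},e^{(\ell_1+\ell_2)/2+\ell_3}\big)$$
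respectively. In both cases $XYZ=e^{|\ell|}$. Admissibility gives $x,y\neq\pm2$ and $\Delta(A,B)\neq0$.

Let $U$ be the set of points moved at most $R=2|\ell|$ by both $A$ and $B$. We claim that $U$ has diameter $O(R)$. After conjugation, suppose that it contains $i$ and $e^di$ with $d\geq0$. Then all entries of $A$ and $B$ are $O(e^{R/2})$, and their lower left entries are $O(e^{R/2-d})$. Now $\Delta$ is a polynomial of degree $4$ in the entries, which vanishes when both lower left entries do. Hence $1\leq|\Delta|\ll e^{2R-d}$, and the claim follows.

For the dumbbell, $u$ and $v$ both lie in $U$, and we apply \eqref{tube} to each. For the theta graph, $u$ lies in $U$. We integrate over $v$ using \eqref{lens} for the first two edges, and then use \eqref{tube} on each range $j-1\leq d(u,Au)\leq j$. This gives the measure $O(R^2X/(1+|x|))$. So in both cases the set of realizations has measure
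$$O\Big(\frac{R^2XY}{(1+|x|)(1+|y|)}\Big).$$

A triple $(x,y,z)$ determines $D$, which divides $\Delta$, and $|\Delta|\leq e^{O(|\ell|)}$. By \eqref{mult} and Lemma \ref{weights}(2), the triple arises from $O(e^{\epsilon|\ell|}s)$ conjugacy classes, where $s^2$ divides $x^2-4$ and $y^2-4$. Summing over $z$, we obtain
$$\sum_{D>1}w_H^D(\ell)\ll e^{2\epsilon|\ell|}\sum_{s\ll e^{|\ell|}}s\Bigg(\sum_{\substack{|x|\ll e^{|\ell|},\ x\neq\pm2\\ s^2\mid x^2-4}}\frac1{1+|x|}\Bigg)^2.$$
In the inner sum, $x$ lies in $O(s^\epsilon)$ classes modulo $s^2$, and $1+|x|\geq s/2$. So this sum is $O(|\ell|s^{\epsilon-1})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
By Lemma \ref{cusp}, it is enough to prove \eqref{tailw} for the terms with $D>1$. Let $e_1$ be an edge with $\ell_{e_1}$ maximal. Since $G$ is trivalent, each component of $G-e_1$ contains a cycle. Since $m\geq2$, one of them contains a subgraph $H$ as in Lemma \ref{ranktwo}. Let $e_2$ be an edge of $H$ with $\ell_{e_2}$ maximal. Each component of $H-e_2$ contains a cycle, and hence so does each component of $G-e_1-e_2$. By (b) and Lemma \ref{cycle},
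$$w^D_{G-e_1-e_2}\ll D^\epsilon,\qquad w^D_{G-e_1}\ll D^\epsilon w_H^D.$$
If $w_G^D\neq0$, then $D$ divides the nonzero integer $\Delta$ attached to generators of $\pi_1(H)$. Therefore
\begin{equation}\label{Dsmall}
D\leq e^{C\ell_{e_2}}\leq e^{C\ell_{e_1}}
\end{equation}
for some $C\geq1$ depending only on $m$.

If $D\leq e^{\ell_{e_1}/4}$, we apply (a) to $e_1$ and then to $e_2$. Together with \eqref{Dsmall}, this gives $w_G^D\ll D^{-1-1/(4C)+\epsilon}$. These terms contribute $O(Q^{-1/(5C)})$ to \eqref{tailw}.

If $D>e^{\ell_{e_1}/4}$, we apply (a) to $e_1$ only, and get $w_G^D\ll e^{-\ell_{e_1}/5}D^\epsilon w_H^D$. By \eqref{Dsmall} and Lemma \ref{ranktwo}, these terms contribute $O(e^{-\ell_{e_1}/6})$. They all vanish unless $Q\leq e^{C\ell_{e_1}}$, so their contribution is $O(Q^{-1/(6C)})$.
\end{proof}

\subsection{A sieve}\label{sect:4.3}
The following is an analogue of Ekedahl's sieve \cite{Ek}.

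\begin{lemma}\label{sieve}
Fix $D$, a compact set $\Omega\subset\H$, and $\delta>0$. Let $x\in\Omega^V$, and let $\ell\in\N^E$ have minimum $\mu\geq\delta|\ell|$. Consider the admissible $\gamma\in\Lambda_D^E$ with $d(x_{e^-},\gamma_ex_{e^+})\leq\ell_e$ for all $e$. For $Y\geq1$, the number of them with $M_p(\gamma)>1$ for some prime $p>Y$ not dividing $D$ is
$$O_{D,\Omega,\delta}\big((Y^{-1}+e^{-\mu/4})\,e^{|\ell|}\big).$$
\end{lemma}

\begin{proof}
Choose a spanning tree and three of the $m+1$ edges outside it, say $e_1,e_2,e_3$. Fix $\gamma_e$ for all other edges, in $O(e^{\ell_e})$ ways each. The based loop defined by $e_j$ has monodromy $A_j=C_j\gamma_{e_j}C_j'$ with $C_j,C_j'\in\Lambda_D$ fixed. If $M_p(\gamma)>1$, then $A_1,A_2,A_3$ have a common invariant line modulo $p$. The condition that $A_j$ preserve a given line confines $\gamma_{e_j}$ to a coset of a congruence subgroup of index $p+1$. By Lemma \ref{spectral}, it holds for $O((p^{-1}+e^{-\mu/4})e^{\ell_{e_j}})$ choices of $\gamma_{e_j}$.

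The primes $Y<p\leq e^{\mu/4}$ thus contribute a proportion $O(\sum_{p>Y}(p+1)p^{-3})=O(Y^{-1})$ of $e^{|\ell|}$.

Now let $p>e^{\mu/4}$. The nonzero integers $\Delta(A_1,A_2)$ and $(\tr A_1)^2-4$ have size $e^{O(|\ell|)}$, so each has $O_\delta(1)$ prime factors in this range. If $A_1$ and $A_2$ are not both scalar modulo $p$, then they leave $O_\delta(1)$ choices for $p\mid\Delta$ and at most two for the line. The condition on $A_3$ saves a factor $e^{-\mu/4}$. If both are scalar, then $A_1$ alone leaves $O_\delta(1)$ choices for $p$. In this case $A_2$ preserves a line which we may fix in advance, and this saves the same factor.
\end{proof}

\section{The mass formula}\label{sect:5}
In this section, we prove the two main theorems. Section \ref{sect:5.1} constructs a weight which detects realizations with long edges. We integrate it in Section \ref{sect:5.2} and sum it over each $\Lambda_D$ in Section \ref{sect:5.3}. The proofs are completed in Section \ref{sect:5.4}. We fix a small $\delta>0$ and put $\mu=\delta\log K$. Terms $o(\cdot)$ may depend on $\delta$.

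\subsection{A weight function}\label{sect:5.1}
Let $G\in\Rcal$. An element $\gamma\in\Gs^E$ defines a local system on $G$ trivialized at the vertices. It also defines a realization, placing each vertex at $o$ in its own trivialization, with edge lengths $\ell_e(\gamma)=d(o,\gamma_eo)$. For $b\in\Gs^V$, put
$$(\gamma^b)_e=b_{e^-}^{-1}\gamma_eb_{e^+}.$$
This keeps the local system and moves the vertex $v$ to $b_vo$. We attach the vectors $u,u'$ of \eqref{cartan} to the half-edges of $e$ at $e^-,e^+$ respectively. Having ordered the half-edges at $v$, we obtain a triple of directions $\xi_v(\gamma)\in\P^1(\R)^3$.

The group $\Gs$ acts properly on the triples of distinct points of $\P^1(\R)$. It has two orbits, which are interchanged by the reflection $\diag(1,-1)$. So there is a continuous, compactly supported, reflection invariant function $\psi\geq0$ on these triples such that
\begin{equation}\label{psi}
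\int_\Gs\psi(b^{-1}\xi)\,db=1\qquad\text{for every }\xi.
\end{equation}
Fix $0<\vartheta\leq\vartheta_0$ such that all triples in the support of $\psi$ subtend angles at least $\vartheta$ at $o$.

\begin{definition}
Put $\Phi_G(\gamma)=\prod_v\psi(\xi_v(\gamma))$ if $\ell_e(\gamma)\geq\mu$ for all $e$ and the boundary traces satisfy $3\leq\varepsilon_ik_i\leq K_i$. Put $\Phi_G(\gamma)=0$ otherwise. If $\rho$ is the local system of $\gamma$, let
$$F_G(\rho)=\int_{\Gs^V}\Phi_G(\gamma^b)\,db.$$
\end{definition}

By reflection invariance, $F_G(\rho)$ depends only on the character of $\rho$. For large $K$, Lemma \ref{unique} applies on the support of $\Phi_G$. There the local system is Schottky, hence admissible, and the edge lengths round up to an element of $\Lcal$.

\begin{lemma}\label{detect}
Uniformly in $\rho$, we have $F_G(\rho)\leq1+o(1)$. Equality holds if $3\leq\varepsilon_ik_i\leq K_i$ and $\rho$ has a $\vartheta$-spread realization on $G$ with all edges of length at least $2\mu$.
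\end{lemma}

\begin{proof}
We may assume that $\gamma$ is $\vartheta$-spread with edges of length at least $\mu$, or at least $2\mu$ for the second claim. By Lemma \ref{unique}(3), the function $b\mapsto\Phi_G(\gamma^b)$ is supported in a fixed compact set. So is $b\mapsto\prod_v\psi(b_v^{-1}\xi_v(\gamma))$. For $b$ in a compact set, \eqref{cartan} gives $\xi_v(\gamma^b)=b_v^{-1}\xi_v(\gamma)+o(1)$ and $\ell_e(\gamma^b)=\ell_e(\gamma)+O(1)$. Both claims now follow from \eqref{psi}.
\end{proof}

\subsection{The real density}\label{sect:5.2}
Let $v_G(y)$ be the density of the image of Lebesgue measure under $P=(P_i)\colon\R_{>0}^E\to\R^n$. Kontsevich's main identity \cite[Section 3.1]{Kon} states that
$$\sum_{G\in\Rcal}\frac{2^{-|V|}}{|\Aut G|}\prod_{e}\frac2{z_{i(e)}+z_{j(e)}}=\sum_{d}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle\prod_{i=1}^n\frac{(2d_i-1)!!}{z_i^{2d_i+1}},$$
where $i(e),j(e)$ are the faces on the two sides of $e$. With $W$ as in \eqref{W}, its inverse Laplace transform is
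\begin{equation}\label{kontsevich}
\sum_{G\in\Rcal}\frac{v_G(y)}{|\Aut G|}=2^{-m}W(y).
\end{equation}

\begin{proposition}\label{real}
We have
\begin{multline*}
\sum_{G\in\Rcal}\frac1{|\Aut G|}\int_{\Gs^E}\Phi_G\,d\gamma\\
=2^mK_1\cdots K_n\Vol_{g,n}(2\log K_1,\dots,2\log K_n)+O(\delta\Mcal)+o(\Mcal).
\end{multline*}
\end{proposition}

\begin{proof}
Multiply the formulas \eqref{cartan} around the $i$th face. For $\vartheta$-spread $\gamma$ with edges of length at least $\mu$, we get
\begin{equation}\label{trace}
k_i=\pm(1+o(1))\prod_{\text{edges}}t_e\prod_{\text{corners}}\det(u,\tilde u).
\end{equation}
Here $u,\tilde u$ are the vectors on the two half-edges at a corner, and the sign depends only on the face.

Replacing one vector $u$ by $-u$ changes the signs of the two faces along its edge. Reflecting the three vectors at a vertex changes the signs of three corners. These operations preserve $\psi$, the measure \eqref{haar}, and the absolute values of the products in \eqref{trace}. They generate all sign changes of $(k_i)$, since the faces are connected through edges and $3$ is odd. We may therefore drop the signs $\varepsilon_i$ at the cost of a factor $2^{-n}$.

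At a vertex with vectors $u_1,u_2,u_3$, put $c_{jl}=|\det(u_j,u_l)|$. Define $r_1,r_2,r_3>0$ by $r_jr_l=c_{jl}$, so that $(r_1r_2r_3)^2=c_{12}c_{13}c_{23}$. For an edge whose half-edges carry $r$ and $r'$, put $x_e=\log(t_err')$. Then
$$\log|k_i|=P_i(x)+o(1),\qquad t_e\,dt_e=\frac{e^{2x_e}\,dx_e}{(rr')^2},\qquad 2x_e=\ell_e+O(1).$$
By \eqref{haar} and Corollary \ref{sums}, it follows that
$$\int\Phi_G\,d\gamma=2^{-n}\,2^{-3m}I^{2m}\int_{\substack{x>0\\P_i(x)\leq\log K_i}}e^{2|x|}\,dx+O(\delta\Mcal)+o(\Mcal),$$
where
$$I=\int_{(S^1)^3}\frac{\psi(u_1,u_2,u_3)}{c_{12}c_{13}c_{23}}\,du_1\,du_2\,du_3.$$

We claim that $I=16$. For $(w_1,w_2,w_3)\in(\R^2)^3$, put $d_{jl}=\det(w_j,w_l)$. The group $\Gs$ acts simply transitively on the generic fibres of the map $(d_{12},d_{13},d_{23})$. Writing $w_3$ in the basis $w_1,w_2$, we see that Lebesgue measure is $db\,dd_{12}\,dd_{13}\,dd_{23}$. Let $\varphi$ be a function on $\R_{>0}^3$ with integral $1$, and integrate $\psi(\R w_1,\R w_2,\R w_3)\varphi(|d_{12}|,|d_{13}|,|d_{23}|)$. By \eqref{psi}, the result is $8$, one for each choice of signs of the $d_{jl}$. In polar coordinates $w_j=\varrho_ju_j$, we have $|d_{jl}|=\varrho_j\varrho_lc_{jl}$ and $\prod d|d_{jl}|=2\prod c_{jl}\prod\varrho_j\,d\varrho_j$. So the result is also $I/2$, proving the claim.

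Since $2|x|=\sum_iP_i(x)$, formula \eqref{kontsevich} gives the main term
$$2^{4m-n}\int_{0<y_i\leq\log K_i}e^{y_1+\dots+y_n}W(y)\,dy\sim2^{4m-n}K_1\cdots K_nW(\log K_1,\dots,\log K_n).$$
Finally, $W$ is homogeneous of degree $3m-n$, and is the top degree part of $\Vol_{g,n}$.
\end{proof}

\subsection{One quaternion algebra}\label{sect:5.3}

\begin{proposition}\label{oneD}
For fixed $D$, we have
$$\sum_{\substack{\rho\in\Ncal,\ D(\rho)=D\\k(\rho)\equiv a\bmod q}}F_G(\rho)=\prod_{p\mid D}\beta_p\prod_{p\nmid D}\alpha_p\int_{\Gs^E}\Phi_G\,d\gamma+o(\Mcal).$$
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_D$. Conjugacy classes of representations $\pi\to\Lambda$ correspond to $\Lambda^V$-orbits on $\Lambda^E$. The irreducible ones have stabilizer $\{\pm1\}$. By \eqref{mult} and unfolding, the sum equals
\begin{equation}\label{unfold}
2^{-\omega(D)}\int_{(\Lambda\backslash\Gs)^V}\sum_{\gamma\in\Lambda^E}\frac{\mathbf 1_{k(\gamma)\equiv a}}{M(\gamma)}\,\Phi_G(\gamma^b)\,db.
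\end{equation}
We may restrict $b$ to a large compact set. Indeed, if $D=1$, Lemma \ref{cusp} and Corollary \ref{sums} show that the rest contributes an arbitrarily small multiple of $\Mcal$. On a compact set, the inner sum is $O(\Mcal)$ by Lemma \ref{spectral}. By dominated convergence, it is enough to evaluate it for each fixed $b$.

Lemma \ref{sieve} allows us to replace $1/M$ by the product of the $1/M_p$ over $p\leq Y$, with an error $O(\Mcal/Y)+o(\Mcal)$. By Lemma \ref{weights}(1), this product is a uniform limit of functions of $\gamma$ modulo principal congruence subgroups. So it suffices to show, for such a subgroup $\Lambda'$ and any $\gamma^0\in\Lambda^E$, that
\begin{equation}\label{equi}
\sum_{\gamma\in\gamma^0(\Lambda')^E}\Phi_G(\gamma^b)=\vol(\Lambda'\backslash\Gs)^{-3m}\int\Phi_G\,d\gamma+o(\Mcal).
\end{equation}

Divide each factor of $\Gs^E$ into cells as in Theorem \ref{sector}, with $\theta=1+\kappa$ and arcs of length at most $\kappa$. The products of cells meeting the support of $\Phi_G$ have total volume $O(\Mcal)$. All their parameters $t_e$ tend to infinity with $K$. So each such product contains the expected number of points $\gamma^b$, up to a uniform factor $1+o(1)$. By \eqref{trace}, each $k_i$ varies by a factor $1+O(\kappa)+o(1)$ on a product of cells. Hence the products which meet one of the boundaries $|k_i|=K_i$ or $\ell_e=\mu$ have volume $O(\kappa\Mcal)+o(\Mcal)$, by the coordinates of Section \ref{sect:5.2} and Corollary \ref{sums}. On the others, the oscillation of $\Phi_G$ tends to zero with $\kappa$. Letting $\kappa\to0$ proves \eqref{equi}.

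By (E2), the average of the weight over the congruence classes is a product of local Haar integrals. A Haar random labelling of the edges gives a Haar random representation of $\pi$, so these are the integrals defining $\alpha_p$ and $\beta_p$. Letting $Y\to\infty$, we find that \eqref{unfold} is, up to $o(\Mcal)$,
$$2^{-\omega(D)}\big(\zeta(2)\phi(D)\big)^{2m-3m}\prod_{p\mid D}\int\mathbf 1_p\,d\rho\ \prod_{p\nmid D}\int\frac{\mathbf 1_p}{M_p}\,d\rho\ \int\Phi_G\,d\gamma.$$
This is the stated main term.
\end{proof}

\subsection{Proofs of Theorems \ref{mainthm} and \ref{mainthm2}}\label{sect:5.4}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $N$ be the number of orbits to be counted, and put
$$S=\sum_{G\in\Rcal}\frac1{|\Aut G|}\sum_{\substack{\rho\in\Ncal\\k(\rho)\equiv a\bmod q}}F_G(\rho).$$
Each orbit has a representative $\rho$ with a reduced realization $f$ on some $G\in\Rcal$. Call the orbit \emph{good} if these can be chosen so that all edges of $f$ have length at least $2\mu$, and no nontrivial element of $\Aut(G)$ fixes $\rho$ up to multiplication by $\Hom(\pi,\pm1)$.

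Suppose that the first condition holds and the second fails for $\sigma$. Then $f$ is $\vartheta$-spread, and Lemma \ref{unique}(3) gives $\ell_e(f)=\ell_{\sigma e}(f)+O(1)$ for all $e$. So Proposition \ref{tail} with $Q=1$, Lemma \ref{linear}(2) and Corollary \ref{sums} show that all but $O(\delta\Mcal)+o(\Mcal)$ orbits are good. They also show that $N\ll\Mcal$.

By Lemma \ref{unique}(3), the pairs $(G,\rho)$ with $F_G(\rho)\neq0$ and $\rho$ in a given $\Gamma(\Sigma)$-orbit all have the same $G$, and these $\rho$ lie in a single $\Aut(G)$-orbit. By Lemma \ref{detect}, every orbit contributes at most $1+o(1)$ to $S$, and every good orbit contributes exactly $1+o(1)$. Hence
$$N=S+O(\delta\Mcal)+o(\Mcal).$$

The terms of $S$ with $D(\rho)\geq Q$ contribute $O(Q^{-\eta}\Mcal)$, by Proposition \ref{tail} and Corollary \ref{sums}. To the finitely many remaining values of $D$ we apply Propositions \ref{oneD} and \ref{real}. Now let $K\to\infty$, then $Q\to\infty$, and then $\delta\to0$. Since $D$ runs over the squarefree integers with $\omega(D)$ even, we have
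$$\sum_D\prod_{p\mid D}\beta_p\prod_{p\nmid D}\alpha_p=\frac12\Big(\prod_p(\alpha_p+\beta_p)+\prod_p(\alpha_p-\beta_p)\Big)=\frac12\,\Sing(a,q).$$
Multiplying by the factor $2^m$ of Proposition \ref{real} gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Good orbits are Schottky by Lemma \ref{unique}(1), which proves (1). Part (2) follows from the same proof with $D$ fixed.

For (3), give each vertex of $\gamma$ in the support of $\Phi_G$ a sign, according to whether the cyclic order of $\xi_v(\gamma)$ agrees with the ribbon structure. The directions $\xi_v$ are within $o(1)$ of the limit points in the three branches of $\tilde G$ at $v$. So all signs are equal if and only if the map $\partial\pi\to\partial\H$ preserves or reverses the cyclic order. This holds if and only if $\rho$ lifts the holonomy of a hyperbolic structure on $\Sigma$ with geodesic boundary.

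Repeat the proof of Theorem \ref{mainthm} with $\Phi_G$ restricted to these $\gamma$, and sum over the $2^n$ choices of $(\varepsilon_i)$. Reflection at a vertex changes only the sign of that vertex. Hence the restriction multiplies the real density by $2\cdot2^{-2m}$. The number of orbits is therefore asymptotic to $2^{n-m}\Sing_mK_1\cdots K_n\Vol_{g,n}(2\log K_1,\dots,2\log K_n)$. Each marked hyperbolic structure has $2^{m+1}$ lifts to $\SL_2(\R)$. For a good orbit, these lifts lie in distinct $\Gamma(\Sigma)$-orbits. Dividing by $2^{m+1}$ gives the constant $2^{n-2m-1}=2^{3-4g-n}$.
\end{proof}

\section{Stokes matrices}\label{sect:6}
In this section, we take $(g,n)=(1,2)$ and transfer Theorem \ref{mainthm} to Stokes matrices. We first recall what we need from \cite[Sections 4.2 and 6.4]{FW}.

There are free generators $\nu_1,\nu_2,\nu_3$ of $\pi$ such that $\nu_1\nu_3$ is a boundary loop, with the following property. The assignment $s_{ij}=\tr\rho(\nu_i\cdots\nu_{j-1})$, for $i<j$, embeds $X_k$ in the space of $4\times4$ unipotent upper triangular matrices. Its image is defined by $u(s)=k_1+k_2$ and $v(s)=k_1k_2$, where $u$ and $v$ are polynomials satisfying
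$$\det(\lambda+s^{-1}s^T)=\lambda^4-v\lambda^3+(u^2-2v-2)\lambda^2-v\lambda+1.$$
Under this embedding, the $B_4$-orbits are the $\Gamma(\Sigma)$-orbits.

\begin{proof}[Proof of Corollary \ref{maincor}]
For $k_1,k_2\geq3$, the equations above give $V_{f_k}(4)=X_k\sqcup X_{-k}$. Every trace on $\pi$ is an integral polynomial in the six entries $s_{ij}$ and the trace of $\nu_1\nu_3$ \cite{Hor}. So a point of $X_{\pm k}$ is integral if and only if its Stokes matrix is. The two notions of degeneracy agree by \cite{Whang3}. Hence $b(k)=h(k)+h(-k)$.

We have $m=2$ and $W(L_1,L_2)=(L_1^2+L_2^2)^2/192$. By Theorem \ref{mainthm}, the sums of $h(k)$ and of $h(-k)$ over $3\leq k_1,k_2\leq K$ are each asymptotic to
$$2\,\Sing_2K^2\,\frac{\big(8(\log K)^2\big)^2}{192}=\frac23\,\Sing_2K^2(\log K)^4.$$
The function $h$ is symmetric in $k_1$ and $k_2$, so it remains to show that the diagonal is negligible. For fixed $J$, cover it by $J$ squares of side $K/J$. By Theorem \ref{mainthm} and inclusion--exclusion, each square carries a proportion $J^{-2}+o(1)$ of the sum. Letting $J\to\infty$ finishes the proof.
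\end{proof}

\end{document}
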